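\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\NN{\mathbb{N}}
\newcommand\LL{\mathcal{L}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\sfs{\mathsf{s}}

\begin{document}
\title{On anisotropic melting for the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-phase Stefan problem in $\RR^n=\RR^k_y\times\RR^m_z$ with positive temperature. Let $\Gamma(y,z)$ be the time at which the point $(y,z)$ melts, and let $\Gamma_0(y)$ be the melting time of a $k$-dimensional ice ball. For every smooth $f(z)=O(|z|^3)$ and all $\varepsilon,N>0$ we construct a solution such that, for some $\kappa>0$,
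\begin{equation*}
\Gamma(y,z)=\Gamma_0(y)+f(z)+O\big(|\Gamma_0(y)|^{1+\kappa}+|\nabla f(z)|^{2-\varepsilon}+|z|^N\big).
\end{equation*}
Thus every critical point with vanishing Hessian is the profile of a melting singularity, in every stratum of positive dimension of the singular set. In particular, the rigidity of the melting rate which is known for radial solutions fails without symmetry. In $\RR^3$, a smooth body of ice can shrink to a point as a needle of length $(T-t)^{\frac1{2\ell}}$ for any integer $\ell\geq2$. It can also do so as a pancake of thickness $T-t$ whose outline is given by an arbitrary analytic function with a strict minimum and vanishing Hessian.
\end{abstract}
\maketitle

\section{Introduction}

The one-phase Stefan problem models a body of ice, held at temperature zero, which melts in the water around it. If $K(t)\subset\RR^n$ is the ice and $\theta$ is the temperature, then
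\begin{equation}\label{stefan}
\left\{\begin{aligned}
&\partial_t\theta-\Delta\theta=0&&\text{in }\RR^n\setminus K(t),\\
&\theta=0,\quad V=|\nabla\theta|&&\text{on }\partial K(t),
\end{aligned}\right.
\end{equation}
where $V$ is the inward normal speed of $\partial K(t)$. We always work in the physical case where $\theta>0$ in the water. The sets $K(t)$ then decrease, and they are the superlevel sets of the \emph{melting time}
\begin{equation*}
\Gamma(x)=\sup\{t\ |\ x\in K(t)\}.
\end{equation*}

Weak solutions are unique and global in time \cite{F,FK}, and their temperature is continuous \cite{CF}. A primitive $u$ of $\theta$ in time solves the parabolic obstacle problem $\partial_tu-\Delta u=-\one_{\{u>0\}}$, see \cite{D}. By the work of Caffarelli \cite{C} and Kinderlehrer and Nirenberg \cite{KN}, the free boundary is smooth away from the \emph{singular points}, at which the blow-up of $u$ is a nonnegative quadratic form. The singular points where this form has an $m$-dimensional kernel make up the stratum $\Sigma_m$, $0\leq m\leq n-1$. Figalli, Ros-Oton and Serra \cite{FRS} obtained the optimal bound for the size of the singular set, and a $C^\infty$ expansion at most points of $\Sigma_{n-1}$. See also Colombo \cite{Co}.

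Much less is known about which singularities actually occur. Herrero and Vel\'azquez \cite{HV} constructed radial solutions with a discrete sequence of melting rates. Their stability in the radial class was studied by Had\v{z}i\'c and Rapha\"el \cite{HR} in 2D and by Zhang \cite{Z} in 3D. Only the first of these rates is compatible with a positive temperature. Indeed, Kriventsov and Weiss \cite[Theorem 1.1]{KW} recently proved that for every radial solution in $\RR^k$ with positive temperature, the radius of the ice ball at a time $\tau$ before its extinction satisfies
\begin{equation}\label{rate}
\lambda(\tau)=\left\{\begin{aligned}
&\sqrt\tau\,e^{-(1+o(1))\sqrt{|\log\tau|/2}},&&k=2,\\
&c_k\sqrt\tau\,|\log\tau|^{-\frac1{k-2}}(1+o(1)),&&k\geq3.
\end{aligned}\right.
\end{equation}
Without symmetry, Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT} showed that near a point of $\Sigma_0$ the free boundary lies between two spheres of radius $\tau^{\frac12+o(1)}$. For the intermediate strata they expect a wide variety of behaviours. A number of non-radial scenarios were derived formally by Andreucci, Herrero and Vel\'azquez \cite{AHV}.

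The corresponding question has a long history for other parabolic equations. Flat blow-up profiles for the semilinear heat equation were constructed by Bricmont and Kupiainen \cite{BK}, and degenerate neckpinches of the mean curvature flow by Angenent and Vel\'azquez \cite{AV}. Merle and Zaag \cite{MZ} found cross-shaped profiles whose leading term degenerates in some directions. Closest in spirit to the present paper is the work of Collot, Merle and Rapha\"el \cite{CMR} on the supercritical heat equation. They start from a radial type II solution, add one space variable, and turn the resulting line of singularities into an isolated, strongly anisotropic one.

We show that for the Stefan problem this can be done with any number of additional variables, and that the profile in these variables is arbitrary. Write
\begin{equation*}
n=k+m,\qquad k,m\geq1,\qquad x=(y,z)\in\RR^k\times\RR^m.
\end{equation*}
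We fix a radial solution $\Theta(y,s)$ of \eqref{stefan} near the origin of $\RR^k$, whose ice $\{|y|\leq\lambda(-s)\}$ shrinks to the origin at $s=0$. It is classical for $s<0$, positive in the water, extended by zero in the ice, and continuous up to $s=0$. For $k\geq2$ any such solution will do, and $\lambda$ obeys \eqref{rate}. For $k=1$ we take
\begin{equation}\label{wave}
\Theta(y,s)=(e^{|y|+s}-1)_+,\qquad\lambda(\tau)=\tau .
\end{equation}
The melting time of this solution is $\Gamma_0(y)=-\lambda^{-1}(|y|)$.

\begin{theorem}[Prescribed melting profile]\label{th1}
Let $f$ be smooth near $0\in\RR^m$ with $f(z)=O(|z|^3)$, and let $\varepsilon\in(0,1)$ and $N>0$. There exist $\kappa>0$ and a weak solution of \eqref{stefan} in $\RR^n$, starting at a negative time from compact ice and a positive, rapidly decaying temperature, with the following properties.
\begin{itemize}
\item Profile: in a neighbourhood of the origin,
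\begin{equation}\label{main}
|\Gamma(y,z)-\Gamma_0(y)-f(z)|\leq|\Gamma_0(y)|^{1+\kappa}+4|\nabla f(z)|^{2-\varepsilon}+4|z|^N .
\end{equation}
\item Stratum: the point $(x,t)=(0,0)$ belongs to $\Sigma_m$, with blow-up $\frac{|y|^2}{2k}$.
\item Isolation: if $|\nabla f(z)|\geq c|z|^{N_0}$ near $0$ for some $c,N_0>0$, the solution can be chosen so that $(0,0)$ is an isolated singular point in space-time.
\end{itemize}
\end{theorem}

When $f$ has a strict maximum we obtain classical solutions whose ice disappears at a single point.

\begin{theorem}[Anisotropic melting dynamics]\label{th2}
Let $g$ be real analytic near $0\in\RR^m$, with $g(z)=O(|z|^3)$ and $g(z)>0$ for $z\neq0$. For small $\tau>0$ set, near the origin,
\begin{equation*}
\mathcal M(\tau)=\{(y,z)\ |\ g(z)\leq\tau,\ |y|\leq\lambda(\tau-g(z))\}.
\end{equation*}
There exist $T,\kappa>0$ and a smooth solution of \eqref{stefan} on $[0,T)$, with positive and rapidly decaying temperature, whose ice is compact, connected, smoothly bounded, and satisfies
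\begin{equation}\label{shape}
\mathcal M(\tau-\tau^{1+\kappa})\subset K(T-\tau)\subset\mathcal M(\tau+\tau^{1+\kappa}),\qquad0<\tau\leq T .
\end{equation}
In particular, the following regimes occur in $\RR^3$ for all integers $\ell,\ell'\geq2$.
\begin{itemize}
\item Needles ($k=2$, $g=z^{2\ell}$): the half-length and the radius of the ice are
\begin{equation*}
(T-t)^{\frac1{2\ell}}(1+o(1))\quad\text{and}\quad\sqrt{T-t}\,e^{-(1+o(1))\sqrt{|\log(T-t)|/2}} .
\end{equation*}
\item Pancakes ($k=1$, $g=z_1^{2\ell}+z_2^{2\ell'}$): the three half-widths of the ice are asymptotic to
\begin{equation*}
(T-t)^{\frac1{2\ell}},\qquad(T-t)^{\frac1{2\ell'}},\qquad T-t .
\end{equation*}
\end{itemize}
\end{theorem}

\begin{remark}
To our knowledge these are the first examples of ice which shrinks to a point outside $\Sigma_0$. They show that the results of \cite{KW,FRT} do not extend to all point extinctions: the diameter of the ice can decay more slowly than any given power of $T-t$. Since $V=|\nabla\theta|$, the needles also satisfy $\int_t^T\|\nabla\theta(t')\|_{L^\infty}dt'\geq c(T-t)^{\frac1{2\ell}}$. So the gradient of a positive temperature can blow up at a rate arbitrarily close to $(T-t)^{-1}$.
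\end{remark}

\begin{remark}
The function $g$ need not be homogeneous, and its leading term may vanish in some directions. Take $n=3$ and $k=1$. For $g=2|z|^6+\mathrm{Re}(z_1+iz_2)^6$ the limiting outline of the ice is a non-convex star with six arms. For $g=z_1^2z_2^2+z_1^6+z_2^6$ the ice is a cross with volume of order $(T-t)^{\frac32}|\log(T-t)|$. Theorem \ref{th1} also covers changes of topology. For $f=\mathrm{Re}(z_1+iz_2)^\ell$, $\ell\geq3$, the ice breaks locally into at least $\ell$ pieces at one isolated singular point.
\end{remark}

\begin{remark}\label{remstab}
These regimes are stable up to finitely many directions, with no symmetry assumption. More precisely, every datum satisfying \eqref{adm} below leads to the stated conclusions after a small correction from a fixed finite-dimensional space. We do not compute the exact codimension. Nor do we prove the converse statement that every point extinction has a form like \eqref{main}. Such a statement would have to allow elliptical cross-sections and a curved axis.
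\end{remark}

As in \cite{HR,Z,CMR}, we build an approximate solution and remove the unstable modes of the error by a topological argument. The main difficulty is that the ice has an edge, where the cross-section collapses. The approximate solution is not valid there, and the edge converges to the singular point. We never linearise near the edge, and we use no energy estimates. The proof has three parts.

(i). \emph{Linear analysis.} The difference of two solutions of the obstacle problem has subcaloric modulus and is caloric away from the ice. When the ice is thin, these facts force its evolution to be close to that of the harmonic oscillator. Brouwer's theorem then produces solutions with any prescribed power decay. This type of finite-dimensional reduction is classical, see \cite{BK,HV}.

(ii). \emph{Approximate solution.} We use the time variable of the radial solution as a coordinate. This variant of the hodograph transform of \cite{KN} fixes the free boundary. We then expand in the derivatives of $f$, rather than in powers of $z$. The expansion is accurate to any order until a time of about $|\nabla f(z)|^{2-\varepsilon}+|z|^N$ before the cross-section at $z$ collapses.

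(iii). \emph{The edge.} We move the centre of the estimates along the axis, an idea used for the semilinear heat equation in \cite{V,MZ}. The remaining short time interval is handled by comparison and by Caffarelli's directional monotonicity argument \cite{C78}.

\medskip
\noindent\textbf{Notations.}
We write $\LL=\partial_t-\Delta$, with $\partial_s$ in place of $\partial_t$ when the time variable is $s$. Inequalities for $\LL$ are understood in the sense of distributions. We set
\begin{equation*}
r=|y|,\qquad R(\tau)=\sqrt\tau\,|\log\tau|,\qquad\Omega=\{1<|y|<2,\ |z|<1\},
\end{equation*}
and $Q_\varrho(x,t)=\overline{B_\varrho(x)}\times[t-\varrho^2,t]$. The norm of $L^2_\rho=L^2(e^{-|\xi|^2/4}d\xi)$ and the associated operator norm are denoted by $\|\cdot\|$. The letter $\eta$ stands for an arbitrarily small positive exponent, on which constants may depend.

Section 2 contains the linear analysis. The approximate solution is built in Section 3 and the exact solution in Section 4. Section 5 proves the two theorems. The appendices collect the comparison estimates and the facts about weak solutions that we use.

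\section{Linear analysis in weighted spaces}

In this section $\tau=-t$, and $m=0$ is allowed.

\subsection{The harmonic oscillator with a thin obstacle}
For $\beta\geq0$, let $e^{t\Delta_\beta}$ be the Dirichlet heat semigroup of $\{|y|>\beta\}\subset\RR^n$, extended by zero. If $k\geq2$, the axis $\{y=0\}$ has zero capacity and $\Delta_0=\Delta$. Set
\begin{equation*}
(P_\beta w)(\xi)=(e^{\frac34\Delta_\beta}w)(\xi/2),\qquad P=P_0 .
\end{equation*}
Then $P=4^{-H}$, where $H=-\Delta+\frac12\xi\cdot\nabla$, with a Dirichlet condition on $\{y=0\}$ if $k=1$. So $P$ is self-adjoint and compact on $L^2_\rho$, and its eigenvalues are of the form $2^{-i}$ with $i\geq0$ an integer. Its eigenfunctions are polynomials on each component of $\{y\neq0\}$.

As $\beta\downarrow0$, the kernel of $P_\beta$ increases to that of $P$. It is dominated by the kernel of the free evolution, which is Hilbert--Schmidt on $L^2_\rho$. Dominated convergence gives
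\begin{equation}\label{HS}
\lim_{\beta\to0}\|P-P_\beta\|=0 .
\end{equation}

\begin{lemma}[One step of the flow]\label{onestep}
Let $1\leq L\leq L'\leq2L$ and $\beta,\mu>0$. Let $w$ be continuous on $\overline{B_L}\times[-1,-\frac14]$, with
\begin{equation*}
|w|\leq1,\qquad\LL|w|\leq\mu,\qquad|\LL w|\leq\mu\ \text{ in }\{|y|>\beta\}.
\end{equation*}
If $k=1$, assume also that $w=0$ on $\{y=0\}$. Then $w_0=w(\cdot,-1)\one_{B_L}$ and $w_1=w(\cdot/2,-\frac14)\one_{B_{L'}}$ satisfy
\begin{equation*}
\|w_1-Pw_0\|\leq2\|P-P_\beta\|\,\|w_0\|+C(\mu+e^{-L^2/16}),
\end{equation*}
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $W=\mu(t+1)+\omega_L$, with $\omega_L$ the barrier \eqref{omega}. The maximum principle in $B_L$, or in its two halves if $k=1$, gives
\begin{equation*}
|w|\leq e^{(t+1)\Delta_0}|w_0|+W .
\end{equation*}
We claim that
\begin{equation*}
|w-e^{(t+1)\Delta_\beta}w_0|\leq(e^{(t+1)\Delta_0}-e^{(t+1)\Delta_\beta})|w_0|+2W .
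\end{equation*}
In $\{|y|\leq\beta\}$ this follows from the previous inequality. It also holds at $t=-1$, and on $\partial B_L$ where $W\geq1$. So it holds in $B_L\cap\{|y|>\beta\}$ by the maximum principle. Since $P-P_\beta$ has a nonnegative kernel, we deduce
\begin{equation*}
|w_1-Pw_0|\leq2(P-P_\beta)|w_0|+2\mu+Ce^{\frac{|\xi|^2}{48}-\frac{L^2}{16}}\quad\text{in }B_{L'} .
\end{equation*}
Outside $B_{L'}$ we use $|Pw_0|\leq1$ and $\|\one_{\{|\xi|>L\}}\|\leq Ce^{-L^2/16}$.
\end{proof}

\subsection{Solutions with prescribed decay}
The next statement will be applied twice, to a linear problem in Section 3 and to the Stefan problem in Section 4. Given $\tau_0>0$, set
\begin{equation*}
\tau_j=4^{-j}\tau_0,\qquad Z_j=\{|x|\leq R(\tau_j)/16,\ \tau_{j+1}\leq\tau\leq\tau_j\}.
\end{equation*}

\begin{proposition}[Bootstrap and selection of the unstable modes]\label{shoot}
Let $0<a<b$ with $2a\notin\NN$. There exist constants $C_0,\beta>0$ and a finite-dimensional normed space $E$ of smooth functions supported in $\overline\Omega$ such that the following holds for all small $\tau_0$.

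For $p\in E$ with $|p|_E\leq\tau_0^a$, let $w^p$ be a continuous function on $\{|x|\leq R(\tau),\ 0<\tau\leq\tau_0\}$ which depends continuously on $p$, locally uniformly. Consider the bound
\begin{equation}\label{boot}
|w^p(x,t)|\leq C_0(|x|^2+\tau)^a\quad\text{for }|x|\leq R(\tau)/4 .
\end{equation}
Assume that for each such $p$:
\begin{itemize}
\item[(H1)] $|w^p|\leq1$, $\LL|w^p|\leq\tau^{b-1}$, and $|w^p(x,-\tau_0)-p(x/\sqrt{\tau_0})|\leq\tau_0^b$.
\item[(H2)] If \eqref{boot} holds for $\tau_{j+1}\leq\tau\leq\tau_0$, then $|\LL w^p|\leq\tau^{b-1}$ in $Z_j\cap\{|y|>\beta\sqrt{\tau_j}\}$ and, when $k=1$, $w^p=0$ on $Z_j\cap\{y=0\}$.
\end{itemize}
Then for some $p$ the bound \eqref{boot} holds for all $0<\tau\leq\tau_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Choice of the constants.} The number $q=4^{-a}$ is not an eigenvalue of $P$. Let $\Pi$ be the spectral projection onto the eigenvalues larger than $q$. There are $q_2<q<q_1$ such that
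\begin{equation*}
\|P^{-j}\Pi\|\leq q_1^{-j},\qquad\|P^j(1-\Pi)\|\leq q_2^j,\qquad j\geq0 .
\end{equation*}
Take a smooth $\chi\geq0$ with $\{\chi>0\}=\Omega$, and let $E=\chi\,\Pi L^2_\rho$. A nonzero element $c$ of $\Pi L^2_\rho$ cannot vanish on $\Omega$, so $\langle\chi c,c\rangle>0$. Hence $\Pi:E\to\Pi L^2_\rho$ is bijective, and we set $|p|_E=\|\Pi p\|$. Fix $A\geq1$ with $\|p\|\leq(A-1)|p|_E$ on $E$. Choose $\gamma>0$, and then $\beta>0$ by \eqref{HS}, so that
\begin{equation}\label{consts}
\gamma\sum_{i\geq0}\Big[\Big(\frac q{q_1}\Big)^i+\Big(\frac{q_2}q\Big)^i\Big]\leq1,\qquad2A\|P-P_\beta\|\leq\frac{\gamma q}2 .
\end{equation}
With $L_j=|\log\tau_j|/16$, define $w_j(\xi)=w^p(\sqrt{\tau_j}\,\xi,-\tau_j)\one_{B_{L_j}}(\xi)$.

\textbf{Step 2. From weighted to pointwise bounds.} We claim that for a suitable $C_0$, independent of $\tau_0$ and $j$,
\begin{equation}\label{L2Linf}
\|w_i\|\leq A\tau_i^a\ \text{ for }0\leq i\leq j\quad\Longrightarrow\quad\eqref{boot}\ \text{ for }\tau\geq\tau_{j+1}.
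\end{equation}
Let $|x|\leq R(\tau)/4$ and $\tau\geq\tau_{j+1}$. If $4(|x|^2+\tau)>\tau_0$, Lemma \ref{local} started at time $-\tau_0$ gives $|w^p|\leq C\tau_0^a$. Otherwise choose $i$ with $4(|x|^2+\tau)\leq\tau_i<16(|x|^2+\tau)$. Then $i\leq j$. In the variable $\xi$, the heat kernel from time $-\tau_i$ to the point $(x,-\tau)$ is bounded in $L^2(e^{|\xi|^2/4}d\xi)$. Lemma \ref{local} and the Cauchy--Schwarz inequality therefore give
\begin{equation*}
|w^p(x,-\tau)|\leq C\big(\|w_i\|+\|\one_{\{|\xi|>L_i\}}\|+\tau_i^b\big)\leq C\tau_i^a .
\end{equation*}
This proves \eqref{L2Linf}.

\textbf{Step 3. The fixed point.} Set $X_0=w_0-p$ and $X_j=w_j-Pw_{j-1}$ for $j\geq1$, so that
\begin{equation*}
w_j=P^jp+\sum_{i\leq j}P^{j-i}X_i .
\end{equation*}
Let $\tilde X_j$ be the point closest to $X_j$ in the ball $\{\|X\|\leq\gamma\tau_j^a\}$. It depends continuously on $p$. By \eqref{consts}, the series $\sum_jP^{-j}\Pi\tilde X_j$ converges uniformly and has norm at most $\tau_0^a$. Brouwer's theorem gives $p\in E$ with $|p|_E\leq\tau_0^a$ and
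\begin{equation*}
\Pi p=-\sum_{j\geq0}P^{-j}\Pi\tilde X_j .
\end{equation*}
For this $p$, the sequence $\tilde w_j=P^jp+\sum_{i\leq j}P^{j-i}\tilde X_i$ satisfies
\begin{equation*}
\tilde w_j=-\sum_{i>j}P^{j-i}\Pi\tilde X_i+P^j(1-\Pi)p+\sum_{i\leq j}P^{j-i}(1-\Pi)\tilde X_i .
\end{equation*}
Hence $\|\tilde w_j\|\leq A\tau_j^a$ for all $j$, again by \eqref{consts}.

\textbf{Step 4. The truncation is inactive.} By (H1), $\|X_0\|\leq C\tau_0^b\leq\gamma\tau_0^a$. Suppose that $X_i=\tilde X_i$ for $i\leq j$. Then $w_i=\tilde w_i$ for $i\leq j$. By \eqref{L2Linf} and (H2), Lemma \ref{onestep} applies in $Z_j$ after rescaling, with $\mu=4\tau_j^b$. For $\tau_0$ small it yields
\begin{equation*}
\|X_{j+1}\|\leq\frac{\gamma q}2\tau_j^a+C\tau_j^b\leq\gamma\tau_{j+1}^a .
\end{equation*}
By induction $w_j=\tilde w_j$ for all $j$, and \eqref{L2Linf} concludes the proof.
\end{proof}

\section{Renormalised equation and approximate solution}

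\subsection{Estimates on the radial solution}
In Sections 3.1--3.3 we write $\tau=-s$. Near the origin, let $U(y,s)$ be the primitive of $\Theta$ in $s$ which vanishes in the ice. Then $\LL U=-\one_{\{U>0\}}$, and
\begin{equation}\label{Ur}
r^{k-1}\partial_rU=\int_\lambda^r(1+\Theta)\varrho^{k-1}d\varrho\quad\text{for }r\geq\lambda .
\end{equation}
Set
\begin{equation*}
d=(r-\lambda(\tau))_+,\qquad\nu=\tfrac12\ \text{ if }k=1,\qquad\nu=0\ \text{ if }k\geq2,
\end{equation*}
and
\begin{equation*}
D=\{\lambda(\tau)\leq r\leq\sqrt\tau\log^2\tau\},\qquad D'=D\cap\{2r\leq\sqrt\tau\log^2\tau\}.
\end{equation*}
For $a\in\RR$, let $S^a$ be the space of functions $G(r,s)$, defined and smooth on $D$ for small $\tau>0$, such that
\begin{equation*}
|\partial_r^i\partial_s^jG|\leq C_{i,j,\eta}\,\tau^{a-\frac i2-j-\eta}\quad\text{for all }i,j\geq0\text{ and }\eta>0 .
\end{equation*}
The loss $\tau^{-\eta}$ absorbs the slowly varying factors in \eqref{rate}. The construction does not use \eqref{rate} itself.

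\begin{lemma}[The radial solution]\label{radial}
Near the origin and for small $\tau$:
\begin{itemize}
\item[(a)] $d/k\leq\partial_rU\leq Cd$ and $d^2/(2k)\leq U\leq Cd^2$.
\item[(b)] $\lambda=o(\sqrt\tau)$ and $\lambda'\geq1$. If $k\geq2$, then $\lambda\geq c\tau^{\frac12+\eta}$.
\item[(c)] $\lambda\in S^{\frac12}$, $\Theta\in S^\nu$, and $\Theta\geq c\tau^{\nu-\frac12+\eta}d$ in $D$.
\item[(d)] $U(y,0^-)\geq\frac{|y|^2}{2k}+|y|^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{Ur}. For $k=1$ the rest is read off from \eqref{wave}, so let $k\geq2$.

\textbf{Step 1. Upper bound for the speed.} Fix $\tau$ and put $\lambda_1=\lambda(\tau)$. Consider the annulus $\{\lambda_1<r<2\lambda_1\}$ between the times $-\lambda^{-1}(2\lambda_1)$ and $-\tau$. There $\Theta$ is subcaloric, vanishes initially and on $\{r=\lambda_1\}$, and is $o(1)$ as $\tau\to0$ by continuity. Comparison with a radial harmonic function gives $\lambda'(\tau)=\partial_r\Theta(\lambda_1,-\tau)=o(1/\lambda_1)$. Thus $\lambda\lambda'\to0$ and $\lambda=o(\sqrt\tau)$.

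\textbf{Step 2. Lower bound away from the ice.} We use a self-similar barrier, as in \cite{FRS,FRT}. Points have zero capacity in $\RR^k$. So the first Dirichlet eigenvalue $\mu$ of $H$ in $\{1/L<|\xi|<L\}$ is smaller than $\eta$ when $L$ is large. If $\varphi$ is the first eigenfunction, then $\tau^\mu\varphi(y/\sqrt\tau)$ is caloric on its support, which lies in the water for small $\tau$. By comparison, $\Theta\geq c\tau^\eta$ on $\{r=\sqrt\tau\}$. The Harnack inequality then gives, for each fixed $\beta>0$ and near the origin,
\begin{equation}\label{lowerTheta}
\Theta\geq c_{\beta,\eta}(r^2+\tau)^\eta\quad\text{for }r\geq\beta\sqrt\tau .
\end{equation}
We insert this with $\eta=\frac12$ into \eqref{Ur} and let $\tau\to0$. We get $U(y,0^-)\geq\frac{r^2}{2k}+cr^3$, which proves (d).

\textbf{Step 3. Lower bound near the ice.} Let $|y_1|\leq\sqrt\tau$, and let $e$ be a unit vector. With $\tau$ frozen, consider
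\begin{equation*}
v=C_1\tau^{1-\eta}\Theta-\sqrt\tau\,\partial_eU\quad\text{in }Q_{\sqrt\tau}(y_1,-\tau).
\end{equation*}
Where $r\leq2\beta\sqrt\tau$, part (a) gives $v-U\geq-C\beta\tau\geq-\tau/(2k+1)$ for a small fixed $\beta$. Elsewhere $v-U\geq0$ by \eqref{lowerTheta} if $C_1$ is large. Lemma \ref{caff} yields $v(y_1,-\tau)\geq0$. Hence
\begin{equation*}
\Theta\geq c\tau^{\eta-\frac12}|\nabla U|\geq c\tau^{\eta-\frac12}d\quad\text{for }r\leq\sqrt\tau .
\end{equation*}
In the rest of $D$ the lower bound in (c) follows from \eqref{lowerTheta}. At the free boundary we obtain $\lambda'\geq c\tau^{\eta-\frac12}$, which completes the proof of (b).

\textbf{Step 4. Higher derivatives.} Rescale parabolically by $\lambda(\tau)$ and straighten the boundary using the variable $r-\lambda$. Then $\Theta$ solves a one-dimensional heat equation with zero boundary value. The drift is the rescaling of $\frac{k-1}r-\partial_r\Theta|_{r=\lambda}$, and it is bounded by Step 1. The $W^{2,1}_p$ estimates make the drift H\"older continuous, and each application of the Schauder estimates then gains one derivative. Together with interior estimates, this gives $|\partial_r^i\partial_s^j\Theta|\leq C\lambda^{-i-2j}$ in $D$ and $|\lambda^{(j)}|\leq C\lambda^{1-2j}$. Now (c) follows from (b).
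\end{proof}

\subsection{Inversion of the linearised operator}

\begin{lemma}[Right inverse]\label{inverse}
Let $a'<a$ be real numbers and $F\in S^{a-1}$. There exists $G\in S^{a'-\nu}$ such that $(\partial_s-\Delta_y)(\Theta G)=F$ in $D'$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth function of $r/(\sqrt\tau\log^2\tau)$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ beyond $\frac34$. For $\tau_0$ small, let $v$ be the bounded solution of
\begin{equation*}
\LL v=\zeta F\ \text{ in }\{|y|>\lambda\}\subset\RR^k,\qquad v=0\ \text{ on }\{|y|\leq\lambda\},\qquad v(\cdot,-\tau_0)=p(\cdot/\sqrt{\tau_0}).
\end{equation*}
Then $\LL|v|\leq|\zeta F|$ in all of $\RR^k$. If $a\leq0$ we take $p=0$, and the maximum principle gives $|v|\leq C\tau^{a'}$.

If $a>0$ we may increase $a'$ and assume that $0<a'<b<a$ and $2a'\notin\NN$. Proposition \ref{shoot} applies with $m=0$ and the exponents $a',b$. Indeed $|\zeta F|\leq\tau^{b-1}$, and (H2) holds because $\lambda=o(\sqrt\tau)$. So for a suitable $p$ we have $|v|\leq C_0(r^2+\tau)^{a'}$ for $r\leq R(\tau)/4$, and $|v|\leq1$ everywhere. We compare $|v|$ with the free heat flow started at time $-\tau'$, where $\tau'=\tau\log^4\tau$. This gives $|v(y,-\tau)|\leq C(\tau')^{a'}$ for $r\leq2\sqrt{\tau'}$.

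In both cases $|v|\leq C\tau^{a'-\eta}$ for $r\leq2\sqrt\tau\log^2\tau$. After averaging over $O(k)$, we may assume that $v$ is radial. The free boundary is uniformly smooth at the parabolic scale $\lambda(\tau)$ if $k\geq2$, by Step 4 above, and at the scale $\sqrt\tau$ if $k=1$. This scale lies between $c\tau^{\frac12+\eta}$ and $\sqrt\tau$, so the Schauder estimates give $v\in S^{a'}$. Finally,
\begin{equation*}
\frac vd=\int_0^1\partial_rv(\lambda+\vartheta d,s)\,d\vartheta\in S^{a'-\frac12},
\end{equation*}
and in the same way $\Theta/d\in S^{\nu-\frac12}$. The lower bound in Lemma \ref{radial}(c) gives $d/\Theta\in S^{\frac12-\nu}$. Hence $G=v/\Theta\in S^{a'-\nu}$.
\end{proof}

\subsection{Expansion in the derivatives of the profile}
We look for an approximate solution $\tilde u$ of the obstacle problem in the implicit form
\begin{equation}\label{ansatz}
\tilde u(x,s+\Phi(x,s))=U(y,s),\qquad\Phi=f(z)+\phi(r,z,s).
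\end{equation}
Let $J=1+\partial_s\Phi$, and let $s=\sfs(x,t)$ be the inverse of $t=s+\Phi(x,s)$. Then
\begin{equation}\label{ds}
\begin{gathered}
\partial_t\sfs=\frac1J,\qquad\nabla\sfs=-\frac{\nabla\Phi}J,\\
\Delta\sfs=-\frac{\Delta\Phi}J+\frac{\partial_s|\nabla\Phi|^2}{J^2}-\frac{|\nabla\Phi|^2\partial_sJ}{J^3}.
\end{gathered}
\end{equation}
In the water we have $\Delta U=1+\Theta$, so
\begin{equation*}
-\LL\tilde u-1=\Theta(1-\partial_t\sfs+\Delta\sfs)+2\nabla\Theta\cdot\nabla\sfs+\partial_s\Theta\,|\nabla\sfs|^2 .
\end{equation*}
Using \eqref{ds} and $\LL\Theta=0$, we obtain the renormalised equation
\begin{equation}\label{renorm}
-J^3(\LL\tilde u+1)=\cE(\Phi):=J^2\LL(\Theta\Phi)+J\partial_s(\Theta|\nabla\Phi|^2)-\Theta|\nabla\Phi|^2\partial_sJ .
\end{equation}
The right side is computed in the variables $(x,s)$, on the known domain $\{r\geq\lambda\}$.

Fix $0<\delta\leq\frac16$. We give a derivative of $f$ of order $j\geq1$ the weight
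\begin{equation*}
\varpi(j)=1-j(\tfrac12-\delta).
\end{equation*}
Let $\cA^a$ be the space of finite sums of terms
\begin{equation*}
\partial^{\alpha_1}f(z)\cdots\partial^{\alpha_l}f(z)\,G(r,s),\qquad l\geq0,\quad|\alpha_i|\geq1,\quad G\in S^{a-\sum_i\varpi(|\alpha_i|)} .
\end{equation*}
These spaces decrease in $a$, and $\cA^a\cA^{a'}\subset\cA^{a+a'}$. Since $\frac{k-1}r\in S^{-\frac12}$, we have
\begin{equation*}
\partial_s,\Delta_y:\cA^a\to\cA^{a-1},\qquad\partial_r:\cA^a\to\cA^{a-\frac12},\qquad\partial_{z_i}:\cA^a\to\cA^{a-\frac12+\delta}.
\end{equation*}
The gain of $\delta$ in the last map lets us treat $z$ as a parameter.

\begin{proposition}[Solution to any order]\label{formal}
For every $M$ there exists $\phi\in\cA^{1+\delta}$ such that $\cE(f+\phi)$ coincides on $D'$ with an element of $\cA^M$.
\end{proposition}

\begin{proof}
We start from $\cE(f)=-\Theta\Delta f+\partial_s\Theta\,|\nabla f|^2\in\cA^{\nu+2\delta}$. For any $\phi\in\cA^{1+\delta}$ and $\Phi=f+\phi$,
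\begin{equation}\label{blocks}
J-1\in\cA^\delta,\qquad(\partial_r\Phi,\nabla_z\Phi)\in\cA^{\frac12+\delta},\qquad\LL(\Theta\Phi)\in\cA^{\nu+\delta}.
\end{equation}
Add to $\phi$ some $\psi\in\cA^{1+b}$ with $b\geq\delta$. The quantities in \eqref{blocks} change by elements of $\cA^b$, $\cA^{\frac12+b}$ and $\cA^{\nu+b}$. By \eqref{renorm}, each term of $\cE(\Phi)-\LL(\Theta\Phi)$ contains at least two of these quantities and belongs to $\cA^{\nu+2\delta}$. It therefore changes by an element of $\cA^{\nu+b+\delta}$. Since also $\Theta\Delta_z\psi\in\cA^{\nu+b+2\delta}$, we get
\begin{equation}\label{variation}
\cE(\Phi+\psi)-\cE(\Phi)-(\partial_s-\Delta_y)(\Theta\psi)\in\cA^{\nu+b+\delta}.
\end{equation}

Suppose that $\cE(\Phi)=F$ on $D'$, where $F\in\cA^{\nu+a}$ and $a\geq2\delta$. Apply Lemma \ref{inverse} to each coefficient of $F$, with a loss of $\delta/2$. This gives $\psi\in\cA^{1+a-\delta/2}$ with $(\partial_s-\Delta_y)(\Theta\psi)=-F$ on $D'$. By \eqref{variation}, $\cE(\Phi+\psi)$ coincides on $D'$ with an element of $\cA^{\nu+a+\delta/2}$. Finitely many steps give the result.
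\end{proof}

\subsection{Return to the original variables}
Define
\begin{equation}\label{sigma}
\sigma(z)=|\nabla f(z)|^{\frac2{1+2\delta}}+|z|^{\frac1{2\delta}} .
\end{equation}
Note that $\sigma(z)=O(|z|^3)$. From now on, whenever a centre $z_0$ has been fixed, we write
\begin{equation*}
x_0=(0,z_0),\qquad\tau=f(z_0)-t .
\end{equation*}

\begin{proposition}[Approximate solution]\label{approx}
For every $b>0$ there exist $\tau_*>0$ and a function $\tilde u(x,t)=U(y,\sfs(x,t))$ with the following properties. For every $z_0$, it is defined and locally of class $W^{2,1}_\infty$ in the region
\begin{equation}\label{region}
\sigma(z_0)\leq\tau\leq\tau_*,\qquad\tau>0,\qquad|x-x_0|\leq4R(\tau).
\end{equation}
In this region,
\begin{equation}\label{app1}
|\sfs+\tau|\leq\tau^{1+\frac\delta2},\qquad|\LL\tilde u+\one_{\{\tilde u>0\}}|\leq\tau^b,
\end{equation}
and at the points where $\tilde u>0$,
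\begin{equation}\label{app2}
\tfrac12\leq\partial_t\sfs\leq2,\qquad|\nabla_y\sfs|\leq\tau^{\frac{1+\delta}2},\qquad|\nabla_z\sfs+\nabla f(z_0)|\leq\tau^{\frac{1+3\delta}2}.
\end{equation}
\end{proposition}

\begin{proof}
Take $\phi$ from Proposition \ref{formal} with $M=b+1$, and extend it to $r<\lambda$ by its value at $r=\lambda$. Consider the set $\mathcal R$ of all $(x,s)$ with $s<0$ small and
\begin{equation*}
\sigma(z)\leq6|s|,\qquad2r\leq\sqrt{|s|}\log^2|s| .
\end{equation*}
On $\mathcal R$ we have $|\partial^\alpha f|\leq C|s|^{\varpi(|\alpha|)}$. For $|\alpha|=1$ this follows from \eqref{sigma}. For $|\alpha|=2$ it follows from $|D^2f|\leq C|z|\leq C|s|^{2\delta}$. For $|\alpha|\geq3$ the exponent is nonpositive. So every element of $\cA^a$ is $O(|s|^{a-\eta})$ on $\mathcal R\cap\{r\geq\lambda\}$. In particular $\phi=O(|s|^{1+\delta-\eta})$ and $J=1+O(|s|^{\delta-\eta})$, and these two bounds persist for $r<\lambda$ because $\lambda\in S^{\frac12}$.

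For fixed $x$ the section of $\mathcal R$ is an interval, on which $s+\Phi$ is strictly increasing. Thus \eqref{ansatz} defines a single function $\tilde u$, independent of any centre. It is smooth up to the boundary of its positivity set, where it vanishes together with its first derivatives. So it is locally in $W^{2,1}_\infty$.

In the region \eqref{region} we have $|z_0|\leq\tau^{2\delta}$ and $|\nabla f(z_0)|\leq\tau^{\frac12+\delta}$. Hence
\begin{gather*}
|z|\leq(1+o(1))\tau^{2\delta},\qquad|\nabla f(z)-\nabla f(z_0)|\leq C\tau^{\frac12+2\delta-\eta},\\
|f(z)-f(z_0)|\leq C\tau^{1+\delta-\eta}.
\end{gather*}
It follows that $\sigma(z)\leq3\tau$, so $(x,s)\in\mathcal R$ for $\tau/2\leq|s|\leq2\tau$. On this interval $s+\Phi=f(z_0)+s+O(\tau^{1+\delta-\eta})$. Therefore $\sfs(x,t)$ exists and obeys the first bound in \eqref{app1}. The second follows from \eqref{renorm}. Finally \eqref{app2} follows from \eqref{ds}, since $\partial_r\phi\in\cA^{\frac12+\delta}$ and $\nabla_z\phi\in\cA^{\frac12+2\delta}$.
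\end{proof}

\section{Initialisation and control of the flow}

Fix $a$ with $2a\notin\NN$ and $2\delta(2a-1)\geq11$, and let $b=a+1$. Let $\tilde u$ be given by Proposition \ref{approx}, and $E,C_0,\beta$ by Proposition \ref{shoot}. The parameter $\tau_0$ is chosen last and is small. We set $R_0=R(\tau_0)$. Note that $|f(z)|+\sigma(z)=o(\tau_0)$ for $|z|\leq4R_0$.

\subsection{Choice of the initial data}
Let $C_2=2+4\sup\Theta$. We call a nonnegative function $\bar u\in W^{2,\infty}(B_{4R_0})$ \emph{admissible} if
\begin{equation}\label{adm}
\left\{\begin{aligned}
&|\bar u-\tilde u(\cdot,-\tau_0)|\leq\tau_0^b,\\
&1<\Delta\bar u\leq C_2\quad\text{a.e. in }\{\bar u>0\},\\
&\Delta\bar u\geq1+\tau_0\quad\text{a.e. in }\sqrt{\tau_0}\,\Omega .
\end{aligned}\right.
\end{equation}
For instance, $\bar u=(1+2\tau_0^b)\tilde u(\cdot,-\tau_0)$ is admissible. Indeed, \eqref{app1} and \eqref{app2} give $1+\frac12\Theta(y,\sfs)\leq\Delta\bar u\leq C_2$ in its positivity set, and $\Theta(y,\sfs)\geq c\tau_0^{\nu+\eta}$ in $\sqrt{\tau_0}\,\Omega$.

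Fix an admissible $\bar u$. By Lemma \ref{radial}, $\bar u\geq c\tau_0$ for $r\geq\sqrt{\tau_0}/2$. For $p\in E$ with $|p|_E\leq\tau_0^a$, set $u_0=\bar u+p(\cdot/\sqrt{\tau_0})$. This function has the same zero set as $\bar u$, and $\Delta u_0>1$ where $u_0>0$. We solve the Stefan problem from time $-\tau_0$ with the data
\begin{equation*}
K_0=\{\bar u=0\}\cap\overline{B_{2R_0}},\qquad
\theta_0=\left\{\begin{aligned}&\Delta u_0-1&&\text{in }B_{2R_0}\setminus K_0,\\&2C_2e^{-|x|^2}&&\text{outside }B_{2R_0}.\end{aligned}\right.
\end{equation*}
Let $v=\int_{-\tau_0}^t\theta$ be as in Appendix B, and put $u=u_0+v$ in $B_{4R_0}$. Then $u$ is nondecreasing in time and depends continuously on $p$. On $K_0$ we have $u=v$, and $\Delta u_0=0$ almost everywhere. So \eqref{weak} gives
\begin{equation}\label{equ}
\LL u\geq-1\ \text{ in }B_{4R_0},\qquad\LL u=-\one_{\{u>0\}}\ \text{ in }B_{2R_0},
\end{equation}
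and $K(t)=\{u(\cdot,t)=0\}\cap\overline{B_{2R_0}}$.

Let $w=u-\tilde u$. Where $w>0$ we have $u>0$, and where $w<0$ we have $\tilde u>0$. By Kato's inequality, \eqref{app1} and \eqref{equ}, in each region \eqref{region} with $t\geq-\tau_0$ and $|z_0|\leq2R_0$,
\begin{equation}\label{kato}
\LL w_-\leq\tau^b\ \text{ in }B_{4R_0},\qquad\LL|w|\leq\tau^b\ \text{ in }B_{2R_0}.
\end{equation}
Moreover $|w|\leq1$ there.

\subsection{Closing the bootstrap}

\begin{proposition}[Decay at the origin]\label{origin}
There exists $p$ such that $|w(x,t)|\leq|t|^{a-\frac12}$ for $-\tau_0\leq t<0$ and $|x|\leq R(|t|)/4$.
\end{proposition}

\begin{proof}
We take $z_0=0$ and apply Proposition \ref{shoot}. The bound \eqref{boot} implies $|w|\leq\tau^{a-\frac12}$, so it suffices to check the hypotheses. (H1) follows from \eqref{adm} and \eqref{kato}.

For (H2), assume \eqref{boot} for $\tau\geq\tau_{j+1}$. In $Z_j\cap\{r>\beta\sqrt{\tau_j}\}$ we have $\tilde u\geq c\beta^2\tau_j$, since $\lambda=o(\sqrt\tau)$. So $u>0$ there as well, and $|\LL w|\leq\tau^b$.

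Now let $k=1$, $|z|\leq R(\tau_j)/16$ and $\varrho=\tau_{j+1}/2$. In $Q_\varrho((0,z),-\tau_{j+1})$ we have $\tilde u=0$, hence $u\leq\tau_j^{a-\frac12}\leq\varrho^2/(2n+1)$. Lemma \ref{caff} gives $u(0,z,-\tau_{j+1})=0$. By monotonicity in time, $u=\tilde u=0$ on $Z_j\cap\{y=0\}$.
\end{proof}

We fix this $p$ for the rest of the paper.

\subsection{Propagation along the axis}
Proposition \ref{origin} covers only a nearly parabolic neighbourhood of the origin, whereas the ice is much longer. We therefore move the centre.

\begin{proposition}[Estimate around every centre]\label{recentre}
Let $|z_0|\leq2R_0$ and $t\geq-\tau_0$. Assume that $\tau=f(z_0)-t$ is positive, $\tau\geq\sigma(z_0)$ and $|x-x_0|\leq R(\tau)/8$. Then
\begin{equation*}
u(x,t)\geq\tilde u(x,t)-\tau^{10}.
\end{equation*}
If moreover $|z_0|\leq\sqrt{\tau_0}$, then $|u-\tilde u|(x,t)\leq\tau^{10}$.
\end{proposition}

\begin{proof}
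Since $|z_0|\leq\tau^{2\delta}$, the choice of $a$ gives $2|z_0|^{2a-1}\leq\tau^{10}$.

\textbf{Case $|z_0|\leq\sqrt{\tau_0}$.} If $t\leq-|z_0|^2$, then $\tau=(1+o(1))|t|$ and $|x|\leq R(|t|)/4$, so Proposition \ref{origin} applies directly. Otherwise we apply Lemma \ref{local} to $|w|$, centred at $(x_0,f(z_0))$ and started at time $-|z_0|^2$. The region involved lies in $B_{2R_0}$, where \eqref{kato} holds. At the starting time, $|w|\leq|z_0|^{2a-1}$ in the ball of radius $R(|z_0|^2)/4$ about the origin. The point $x$ is at distance at least $R(|z_0|^2)/10$ from the complement of this ball. So the complement contributes at most $Ce^{-c\log^2|z_0|}$ to the heat flow. Hence
\begin{equation*}
|w(x,t)|\leq|z_0|^{2a-1}+C|z_0|^{2b}\leq\tau^{10}.
\end{equation*}

\textbf{Case $|z_0|>\sqrt{\tau_0}$.} We apply Lemma \ref{local} to $w_-$, with the same centre, started at time $-\tau_0$. The region involved lies in $B_{4R_0}$, and initially $|w|\leq C\tau_0^a$. Hence $w_-(x,t)\leq C\tau_0^a\leq C|z_0|^{2a}\leq\tau^{10}$.
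\end{proof}

\section{Proof of the main theorems}

\subsection{Collapse of the cross-sections}
The approximate solution gives no information after the time $f(z)-\sigma(z)$. We show by comparison that the cross-section at $z$ disappears soon afterwards.

\begin{lemma}[Collapse time]\label{collapse}
Let $(y,z_0)\in K_0$. Then $\Gamma(y,z_0)\leq f(z_0)+2\sigma(z_0)$. If $|y|^2>\sigma(z_0)$, then $\Gamma(y,z_0)\leq f(z_0)-|y|^2$.
\end{lemma}

\begin{proof}
Recall that $|y|\leq\sqrt{\tau_0}/2$ on $K_0$. If $|y|^2>\sigma(z_0)$, we use Proposition \ref{recentre} with $\tau=|y|^2$. It gives $u(y,z_0,f(z_0)-\tau)\geq c\tau-\tau^{10}>0$, which proves both claims in this case.

Now let $|y|^2\leq\sigma(z_0)$, and fix any $\tau$ with $\sigma(z_0)<\tau\leq\tau_0/4$. Extend $U$ to nonnegative times by
\begin{equation*}
U(y,s)=\frac{|y|^2}{2k}+y_1^4+12sy_1^2+12s^2,\qquad s\geq0,
\end{equation*}
where $y_1$ is the first coordinate of $y$. For $s\neq0$ we have $\LL U=-1$ wherever $U>0$. At $s=0$ the function jumps downwards, by Lemma \ref{radial}(d). Consider
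\begin{equation*}
h(x,t)=\big(U(y,t-f(z_0)-\tau)-u(x,t)\big)_+
\end{equation*}
in the cylinder $B_{R(\tau)/8}(x_0)\times[f(z_0)-\tau,f(z_0)+2\tau]$. By \eqref{equ}, $h$ is subcaloric before and after its downward jump, and $h\leq1$. At the initial time $U(y,-2\tau)\leq\tilde u$, so $h\leq\tau^{10}$ by Proposition \ref{recentre}. After rescaling by $\sqrt\tau$, the barrier bound \eqref{barrier} with $L=|\log\tau|/8$ holds on both time intervals. It gives $h\leq2\tau^{10}$ in $B_{2\sqrt\tau}(x_0)$. Therefore
\begin{equation*}
u(y,z_0,f(z_0)+2\tau)\geq12\tau^2-2\tau^{10}>0 .
\end{equation*}
We conclude by letting $\tau\downarrow\sigma(z_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Choose $\delta\leq\frac16$ with $\frac2{1+2\delta}\geq2-\varepsilon$ and $\frac1{2\delta}\geq N$. For the last assertion of the theorem we also require $\frac1{2\delta}>2N_0$.

\textbf{Step 1. The melting time.} Let $x=(y,z)\neq0$ be close to the origin. Put $\mu=\lambda^{-1}(|y|)=-\Gamma_0(y)$ and $\sigma=\sigma(z)$, and use the centre $z_0=z$. We claim that
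\begin{equation}\label{Gamma}
|\Gamma(x)+\mu-f(z)|\leq\mu^{1+\frac\delta4}+4\sigma .
\end{equation}
This gives \eqref{main} with $\kappa=\delta/4$.

For the lower bound, let $\tau=\mu+\mu^{1+\delta/4}+\sigma$, so that $\tau-\mu\geq c\tau^{1+\delta/4}$. In the cylinder $Q=Q_{\tau^2}(x,f(z)-\tau)$, \eqref{app1} gives $-\sfs\geq\mu+\tau^2$. Since $\lambda'\geq1$, we get $\lambda(-\sfs)\geq|y|+\tau^2$, and so $\tilde u=0$ in $Q$. Proposition \ref{recentre} gives $u\leq(2\tau)^{10}$ in $Q$. By Lemma \ref{caff}, $u(x,f(z)-\tau)=0$. That is, $x\in K_0$ and $\Gamma(x)\geq f(z)-\tau$.

For the upper bound, suppose first that $\mu\leq2\sigma$. Then Lemma \ref{collapse} gives $\Gamma(x)\leq f(z)-\mu+4\sigma$. If $\mu>2\sigma$, let $\tau=\mu-\mu^{1+\delta/4}\geq\sigma$. At the point $(x,f(z)-\tau)$ we have $-\sfs\leq\mu-\mu^2$, hence $|y|-\lambda(-\sfs)\geq\mu^2$. So $u\geq\mu^4/(2k)-\tau^{10}>0$ there, and $\Gamma(x)\leq f(z)-\tau$.

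This proves \eqref{Gamma} for $x\neq0$. Lemma \ref{collapse} and the closedness of the sets $K(t)$ give $\Gamma(0)=0$.

\textbf{Step 2. The blow-up.} Let $t\uparrow0$ with $|x|\leq C\sqrt{|t|}$. By Proposition \ref{origin} and \eqref{app1}, $u=U(y,t)+o(|t|)$. By \eqref{Ur}, together with $\lambda(\tau)=o(\sqrt\tau)$ and $\Theta(0,0)=0$, we have $U(y,t)=\frac{|y|^2}{2k}+o(|t|)$. So the origin is a singular point with blow-up $\frac{|y|^2}{2k}$.

\textbf{Step 3. Regularity at the other points.} Assume that $|\nabla f(z)|\geq c|z|^{N_0}$. By the choice of $\delta$, near the origin,
\begin{equation}\label{gradf}
|\nabla f(z)|\geq c\,\sigma(z)^{\frac12+\delta}.
\end{equation}
Let $(x_*,t_*)\neq(0,0)$ be a free boundary point close to the origin. Write $x_*=(y_*,z_0)$, $\mu=\lambda^{-1}(|y_*|)$ and $\sigma=\sigma(z_0)$. The bounds in \eqref{Gamma} are continuous in $x$, so
\begin{equation}\label{tstar}
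|t_*+\mu-f(z_0)|\leq\mu^{1+\frac\delta4}+4\sigma .
\end{equation}
In particular $x_*\neq0$. We have $|\LL w|\leq2$. Proposition \ref{recentre} and the interior gradient estimate on cylinders of radius $\tau^5$ give, for small $\tau\geq\sigma$,
\begin{equation}\label{gradw}
|w|+|\nabla w|\leq C\tau^5\quad\text{for }|x-x_0|\leq R(\tau)/16 .
\end{equation}
We will find a vector $e$ and a radius $\varrho>0$ such that
\begin{equation}\label{mono}
e\cdot\nabla u-u>-\frac{\varrho^2}{2n+1}\quad\text{in }Q_\varrho(x_*,t_*).
\end{equation}
Below, $d$ and $\Theta$ are evaluated at $(y,\sfs(x,t))$.

\emph{Away from the edge: $\mu\geq10\sigma$.} By \eqref{tstar}, $\tau=f(z_0)-t_*$ lies in $[\mu/2,2\mu]$. Take $e=(y_*/|y_*|,0)$ and $\varrho=\tau^2$. Note that $\varrho\ll\mu\leq|y_*|$. Lemma \ref{radial}(c) gives $\Theta\leq C\tau^{-\frac12-\eta}d$. With \eqref{app2} and Lemma \ref{radial}(a), we get in $Q_\varrho(x_*,t_*)$
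\begin{equation*}
e\cdot\nabla\tilde u\geq\frac d{2k}-C\tau^{\frac\delta2-\eta}d\geq\frac d{4k}\geq\tilde u .
\end{equation*}
By \eqref{gradw}, $e\cdot\nabla u-u\geq-C\tau^5$ there, which gives \eqref{mono}.

\emph{Near the edge: $\mu<10\sigma$.} Now $|t_*-f(z_0)|\leq15\sigma$. Take
\begin{equation*}
\tau=20\sigma,\qquad\varrho=\tau^2,\qquad e=-\tau^{-\frac12}\Big(0,\frac{\nabla f(z_0)}{|\nabla f(z_0)|}\Big).
\end{equation*}
Consider the time $f(z_0)-\tau$ and the ball $B_{R(\tau)/16}(x_0)$. By \eqref{app2} and \eqref{gradf}, $e\cdot\nabla\sfs\geq c\tau^\delta$ wherever $\tilde u>0$. Lemma \ref{radial} then gives
\begin{equation*}
e\cdot\nabla\tilde u=\Theta\,e\cdot\nabla\sfs\geq c\tau^{\delta+\eta}d\geq CR(\tau)d\geq\tilde u .
\end{equation*}
So $h=(u-e\cdot\nabla u)_+$ is at most $C\tau^{\frac92}$ at that time, by \eqref{gradw}. The function $h$ is continuous and vanishes in the ice, and $\LL(u-e\cdot\nabla u)=-1$ in the water. Hence $h$ is subcaloric. It is also bounded by $C\tau^{-\frac12}$. We normalise $h$, rescale, and apply \eqref{barrier} with $L=|\log\tau|/16$. This gives
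\begin{equation*}
h\leq C\tau^{\frac92}\quad\text{in }B_{2\sqrt\tau}(x_0)\times[f(z_0)-\tau,f(z_0)+2\tau].
\end{equation*}
This set contains $Q_\varrho(x_*,t_*)$, because $|y_*|\leq\lambda(\tau)\leq\sqrt\tau$. Since $\varrho^2=\tau^4$, we again obtain \eqref{mono}.

The strict inequality \eqref{mono} persists under small changes of $e$ and of $(x_*,t_*)$. By Lemma \ref{caff}, $e'\cdot\nabla u\geq0$ near $(x_*,t_*)$ for all $e'$ in an open set. The same holds for the blow-up at this point. A nonzero quadratic form is not monotone in an open set of directions, so the point is regular. \qed

\subsection{Proof of Theorem \ref{th2}}
\textbf{Step 1. The error is smaller than the profile.} By the \L ojasiewicz inequalities \cite{L}, there is $N_0$ such that $g\geq c|z|^{N_0}$ and $|\nabla g|\geq cg$ near $0$. In particular the last assertion of Theorem \ref{th1} applies to $f=-g$.

We use Glaeser's argument to bound the gradient. Fix $C_3$ such that, for all small $z$, we have $|\nabla g(z)|\leq C_3|z|^2$ and $|D^2g|\leq C_3|z|$ on $B_{2|z|}$. Taylor's formula gives
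\begin{equation*}
0\leq g\Big(z-\frac{\nabla g(z)}{C_3|z|}\Big)\leq g(z)-\frac{|\nabla g(z)|^2}{2C_3|z|}.
\end{equation*}
Hence $|\nabla g|^2\leq2C_3|z|g\leq Cg^{1+1/N_0}$. By \eqref{sigma}, if $\delta$ is small in terms of $N_0$ and $\tau_0$ is small, then
\begin{equation}\label{sigmag}
\sigma(z)\leq g(z)^{1+\delta}\leq\tfrac14g(z)\quad\text{for }|z|\leq2R_0 .
\end{equation}
We take the solution constructed above with these parameters.

\textbf{Step 2. Extinction and shape.} By Lemma \ref{collapse} and \eqref{sigmag}, $\Gamma<0$ on $K_0\setminus\{0\}$. So the compact sets $K(t)$ decrease to $\{0\}$ as $t\uparrow0$. Let $G(x)=\lambda^{-1}(|y|)+g(z)$, so that $\mathcal M(\tau)=\{G\leq\tau\}$. From \eqref{Gamma} and \eqref{sigmag},
\begin{equation*}
|\Gamma+G|\leq5G^{1+\frac\delta4}\quad\text{near the origin}.
\end{equation*}
Since $K(-\tau)=\{\Gamma\geq-\tau\}$, this set satisfies the inclusions in \eqref{shape} for small $\tau$, with $\kappa=\delta/5$.

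\textbf{Step 3. Smoothness.} Choose $T>0$ small. For $-2T\leq t<0$ the whole free boundary is close to the origin, so it consists of regular points. The solution is therefore classical on this time interval, and the sets $K(t)$ move by a smooth isotopy. In particular no component of the ice disappears before time $0$. Every component thus contains the origin, so $K(t)$ is connected. The temperature is positive and rapidly decaying by Appendix B. We restart the solution at time $-T$ and translate time by $T$. The rates for needles and pancakes follow from \eqref{shape}, \eqref{rate} and \eqref{wave}. \qed

\appendix
\section{Comparison estimates}

The first lemma is a standard argument of Caffarelli \cite{C,C78}.

\begin{lemma}[Almost positivity]\label{caff}
Let $u\geq0$ and $v$ be continuous on $Q=Q_\varrho(x_*,t_*)$. Assume that $\LL u=-1$ and $\LL v=0$ in $\{u>0\}$, and that $v=0$ on $\{u=0\}$. If $v-u\geq-\varrho^2/(2n+1)$ in $Q$, then $v\geq u$ at $(x_*,t_*)$. In particular, if $u\leq\varrho^2/(2n+1)$ in $Q$, then $u(x_*,t_*)=0$.
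\end{lemma}

\begin{proof}
The function $v-u+(|x-x_*|^2+t_*-t)/(2n+1)$ is caloric in $\{u>0\}$. It is nonnegative on $\{u=0\}$ and on the parabolic boundary of $Q$, hence also at $(x_*,t_*)$. For the last claim take $v=0$.
\end{proof}

To localise, we use the positive caloric function
\begin{equation}\label{omega}
\omega_L(x,t)=2^ne^{-\frac{L^2}{16}}(3-t)^{-\frac n2}e^{\frac{|x|^2}{4(3-t)}},\qquad-1\leq t\leq2 .
\end{equation}
It satisfies $\omega_L\geq1$ for $|x|\geq L$, and $\omega_L\leq2^ne^{\frac{|x|^2}{12}-\frac{L^2}{16}}$ for $t\leq0$. If $0\leq h\leq1$ is subcaloric in $B_L\times(-1,2]$, the maximum principle gives
\begin{equation}\label{barrier}
h\leq\sup_{B_L}h(\cdot,-1)+\omega_L,\qquad\text{where }\omega_L\leq Ce^{-\frac{L^2}{16}}\text{ for }|x|\leq2 .
\end{equation}

\begin{lemma}[Localisation]\label{local}
Let $b>0$ and $0<\tau''<\tau'\leq e^{-2}$, and write $\tau=-t$. Let $h$ be continuous on $\{|x|\leq R(\tau),\ \tau''\leq\tau\leq\tau'\}$, with $0\leq h\leq1$ and $\LL h\leq\tau^{b-1}$. Then for $|x|\leq R(\tau'')/4$,
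\begin{equation*}
h(x,-\tau'')\leq e^{(\tau'-\tau'')\Delta}\big(h(\cdot,-\tau')\one_{B_{R(\tau')}}\big)(x)+C(\tau')^b,
\end{equation*}
where $C$ depends only on $n$ and $b$.
\end{lemma}

\begin{proof}
Let $\mu_i=4^{-i}\tau'$ for $i\geq0$, let $L_i=|\log\mu_i|/2$, and set
\begin{equation*}
W(x,t)=\sum_{\mu_i>\tau''}\omega_{L_i}\Big(\frac x{\sqrt{\mu_i}},\frac t{\mu_i}\Big).
\end{equation*}
If $|x|=R(\tau)$ and $\mu_{i+1}\leq\tau\leq\mu_i$, then $|x|\geq L_i\sqrt{\mu_i}$. So $W\geq1$ on the lateral boundary. By the maximum principle, $h$ is at most the heat flow of its initial values plus $W+(\tau')^b/b$. If $|x|\leq R(\tau'')/4$, then $|x|\leq L_i\sqrt{\mu_i}/2$ for each index in the sum, since $R$ is increasing. Hence $W(x,-\tau'')\leq2^n\sum_ie^{-L_i^2/24}\leq C(\tau')^b$.
\end{proof}

\section{Cauchy theory and regularity of weak solutions}

We recall the classical facts used above, see \cite{D,FK,F}. Let $K_0\subset\RR^n$ be compact. Let $\theta_0$ be bounded with Gaussian decay, zero on $K_0$ and positive almost everywhere outside $K_0$. There is a unique $v\geq0$, bounded on finite time intervals and locally in $W^{2,1}_p$ for all $p<\infty$, such that
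\begin{equation}\label{weak}
\LL v\geq\theta_0-\one_{K_0},\quad\text{with equality in }\{v>0\},\qquad v(\cdot,t_0)=0 .
\end{equation}
The weak solution of \eqref{stefan} is given by $\theta=\partial_tv$ and $K(t)=\{v(\cdot,t)=0\}$ for $t>t_0$. By the comparison principle,
\begin{equation*}
0\leq\theta\leq e^{(t-t_0)\Delta}\theta_0,
\end{equation*}
and two solutions with the same $K_0$ satisfy $|v-v'|\leq(t-t_0)\|\theta_0-\theta_0'\|_{L^\infty}$. The strong maximum principle gives $K(t)\subset K_0$. The temperature is caloric in $\{v>0\}$. It is also positive there: otherwise it would vanish at the same point at all earlier times, and so would $v$.

In the interior of $K_0$ we have $\LL v=-\one_{\{v>0\}}$. There the following alternative holds at every free boundary point $(x_*,t_*)$ with $t_*>t_0$, by \cite{C,KN,B}; see also \cite[Section 3]{FRS}.
\begin{itemize}
\item The point is regular. Near it, $\partial K(t)$ is a smooth hypersurface depending smoothly on $t$, the temperature is smooth up to it, and \eqref{stefan} holds classically.
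\item The point is singular. As $\varrho\to0$, the functions $\varrho^{-2}v(x_*+\varrho x,t_*+\varrho^2t)$ converge locally uniformly to a nonnegative quadratic form in $x$ with Laplacian $1$.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AHV}Andreucci, D.; Herrero, M. A.; Vel\'azquez, J. J. L. The classical one-phase Stefan problem: a catalog of interface behaviors. Surveys Math. Indust. 9 (2001), 247--337.
\bibitem{AV}Angenent, S. B.; Vel\'azquez, J. J. L. Degenerate neckpinches in mean curvature flow. J. Reine Angew. Math. 482 (1997), 15--66.
\bibitem{B}Blanchet, A. On the singular set of the parabolic obstacle problem. J. Differential Equations 231 (2006), 656--672.
\bibitem{BK}Bricmont, J.; Kupiainen, A. Universality in blow-up for nonlinear heat equations. Nonlinearity 7 (1994), 539--575.
\bibitem{C}Caffarelli, L. A. The regularity of free boundaries in higher dimensions. Acta Math. 139 (1977), 155--184.
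\bibitem{C78}Caffarelli, L. A. Some aspects of the one-phase Stefan problem. Indiana Univ. Math. J. 27 (1978), 73--77.
\bibitem{CF}Caffarelli, L. A.; Friedman, A. Continuity of the temperature in the Stefan problem. Indiana Univ. Math. J. 28 (1979), 53--70.
\bibitem{CMR}Collot, C.; Merle, F.; Rapha\"el, P. Strongly anisotropic type II blow up at an isolated point. J. Amer. Math. Soc. 33 (2020), 527--607.
\bibitem{Co}Colombo, G. Generic regularity in time for solutions of the Stefan problem in 4+1 dimensions. arXiv:2504.11876.
\bibitem{D}Duvaut, G. R\'esolution d'un probl\`eme de Stefan (fusion d'un bloc de glace \`a z\'ero degr\'e). C. R. Acad. Sci. Paris S\'er. A-B 276 (1973), A1461--A1463.
\bibitem{FRS}Figalli, A.; Ros-Oton, X.; Serra, J. The singular set in the Stefan problem. J. Amer. Math. Soc. 37 (2024), 305--389.
\bibitem{FRT}Fioravanti, G.; Ros-Oton, X.; Torres-Latorre, C. Extinction rates for nonradial solutions to the Stefan problem. arXiv:2504.06971.
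\bibitem{F}Friedman, A. Variational Principles and Free-Boundary Problems. Wiley, New York, 1982.
\bibitem{FK}Friedman, A.; Kinderlehrer, D. A one phase Stefan problem. Indiana Univ. Math. J. 24 (1975), 1005--1035.
\bibitem{HR}Had\v{z}i\'c, M.; Rapha\"el, P. On melting and freezing for the 2D radial Stefan problem. J. Eur. Math. Soc. 21 (2019), 3259--3341.
\bibitem{HV}Herrero, M. A.; Vel\'azquez, J. J. L. On the melting of ice balls. SIAM J. Math. Anal. 28 (1997), 1--32.
\bibitem{KN}Kinderlehrer, D.; Nirenberg, L. Regularity in free boundary problems. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 373--391.
\bibitem{KW}Kriventsov, D.; Weiss, G. S. A complete classification of singularities for radial solutions of the Stefan problem. arXiv:2610.05434.
\bibitem{L}\L ojasiewicz, S. Ensembles semi-analytiques. I.H.E.S., Bures-sur-Yvette, 1965.
\bibitem{MZ}Merle, F.; Zaag, H. On degenerate blow-up profiles for the subcritical semilinear heat equation. arXiv:2205.06795.
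\bibitem{V}Vel\'azquez, J. J. L. Higher dimensional blow up for semilinear parabolic equations. Comm. Partial Differential Equations 17 (1992), 1567--1596.
\bibitem{Z}Zhang, C. On melting for the 3D radial Stefan problem. arXiv:2401.17811.
\end{thebibliography}
\end{document}
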